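# Freeze-Tag: a constant factor in trees, planar graphs and polygons, and O(log log n) in every metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time constant-factor approximation for the Freeze-Tag Problem in weighted trees, planar graphs, minor-free graphs and polygons. This answers a question of Arkin, Bender, Fekete, Mitchell and Skutella. In arbitrary metrics we improve the ratio $O(\sqrt{\log n})$ of Könemann, Levin and Sinha to $O(\log\log n)$, and obtain a constant ratio in quasi-polynomial time. Both results follow from one reduction: to wake all robots almost optimally, it suffices to be able to wake $m^{\Omega(1)}$ robots about as fast as the best schedule wakes $m$.

## 1. Introduction

In the Freeze-Tag Problem, one awake robot stands at a point $o$ of a metric space, and a set $V$ of $n$ robots sleep at given points. Several robots may share a point. Awake robots move at unit speed and wake the robots they reach. The goal is to minimize the time at which the last robot wakes. Write OPT for the optimum.

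**Previous results.** The problem was introduced by Arkin et al. [3], who proved that it is NP-hard on weighted stars and NP-hard to approximate within a factor below $5/3$ in general. The best known ratio for general metrics is $O(\sqrt{\log n})$, due to Könemann, Levin and Sinha [9]. To our knowledge this is also the best known ratio for trees, and the best for ultrametrics is $2^{O(\sqrt{\log\log n})}$ (see [3, Table 1]). Constant ratios are known for stars and fixed-dimensional $\ell_p$ spaces [3], and for unweighted graphs with one robot per vertex [4].

Arkin et al. [3] ask whether there is an $O(1)$-approximation for points in a polygon under geodesic distance, noting that it would also apply to trees. The constant-factor algorithm for polygons in [11] adds extra robots to the instance, so it does not answer this question.

**New results.** All our algorithms are deterministic.

**Theorem 1.** There is an absolute constant $c$ such that Freeze-Tag has a polynomial-time $c$-approximation in each of the following settings:

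1. edge-weighted planar graphs with any number of robots (possibly zero) at each vertex, and in particular trees and ultrametrics;
2. polygons, with or without holes, under geodesic distance;
3. edge-weighted graphs excluding a fixed minor, where only the running time depends on the minor.

**Theorem 2.** For every integer $k\ge1$, Freeze-Tag in arbitrary metrics has an $O(k)$-approximation running in time $n^{O((\log n)^{1/k})}$, with absolute implied constants. In particular, it has a polynomial-time $O(\log\log n)$-approximation and a quasi-polynomial-time $O(1)$-approximation.

So no superconstant ratio is NP-hard unless NP has quasi-polynomial-time algorithms. We do not obtain a constant ratio in polynomial time for *arbitrary* metrics; that question remains open. We make no attempt to optimize constants.

**Approach.** Bonichon, Casteigts, Gavoille and Hanusse [6] bound the wake-up time of a planar unit disk by recruiting a team in a dense region, returning to the center, and dispatching the team to the other regions. They also order robots in a heap by distance. We use these two ideas at every scale of a general metric. The role of a dense region is played by a set of robots that can be woken quickly.

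Section 2 reduces Freeze-Tag to finding such sets, and Section 3 puts that task in a normal form. Sections 4 and 5 solve it in general metrics and in graphs with path separators.

**Conventions.** Logarithms are base 2. The *depth* $\operatorname{dep}(A)$ of a rooted tree of robots is the greatest metric length of a path from its root. A *team* is a rooted tree on distinct robots in which each node has at most two children. A connected subtree of a team is a team of no greater depth.

A robot that reaches the root of a sleeping team $A$ can wake it in time $\operatorname{dep}(A)$. Conversely, an optimal schedule gives a team spanning $V$ of depth at most OPT [3]. Every robot is within distance OPT of $o$. Hence the number of awake robots can always be doubled, or the job finished, in time $2\,\mathrm{OPT}$.

## 2. Recruiting is enough

Let $\tau_m(W)$ be the least depth of a team of $m$ robots from $W\subseteq V$. Fix $C=4608$. For $\alpha\ge1$, an *$\alpha$-recruiter* takes $W$ and an integer $q\ge2$ with $|W|\ge q^C$. It returns a team of $q$ robots from $W$ of depth at most $\alpha\,\tau_{q^C}(W)$.

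**Proposition 3.** Polynomially many calls to an $\alpha$-recruiter, with polynomial additional time, give an $O(\alpha)$-approximation for Freeze-Tag.

We begin with the recruit-and-dispatch step.

**Lemma 4.** Suppose one awake robot is at $x$, and there are at most $q^K$ disjoint sleeping teams $B_j$ of $q\ge2$ robots each. Let
$$\rho_j=d(x,\operatorname{root}B_j)+\operatorname{dep}(B_j).$$
There is a schedule that, for every $j$, wakes $B_j$ and leaves a robot with no further duties at its root by time $2(K+1)\rho_j$.

*Proof.* To *serve* $B_j$, a robot walks from $x$ to its root and wakes it. All $q+1$ robots then return to the root. One stays there and the other $q$ go to $x$. This takes time at most $2\rho_j$.

Place the teams in a $q$-ary heap in nondecreasing order of $\rho_j$. The initial robot serves the top team, and the $q$ robots returning from a team serve its children in the heap. Team $B_j$ has at most $K$ proper ancestors, each with key at most $\rho_j$. ∎

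*Proof of Proposition 3.* Put
$$q_0=64,\qquad M_i=q_i^{2C+1},\qquad q_{i+1}=q_iM_i .$$
If $n<8M_0$, repeated doubling suffices. Otherwise let $L$ be the largest index with $8M_L\le n$.

**Step 1: pack teams.** For $i=L,\dots,0$, do the following. Let $W$ be the set of robots not reserved at scales above $i$. While $|W|\ge q_i^{2C}$, recruit a team of $q_i^2$ robots from $W$, add it to a family $\mathcal P_i$, and delete it from $W$. In each $A\in\mathcal P_i$, *reserve* a connected subtree $\hat A$ of $q_i$ robots that contains the root.

The teams $\hat A$ are disjoint over all scales, and scale $i$ reserves at most $n/q_i$ robots. Moreover:

> (P) If $S$ is a team of $q_i^{2C}$ robots, none reserved above scale $i$, then some $A\in\mathcal P_i$ meets $S$ and has $\operatorname{dep}(A)\le\alpha\operatorname{dep}(S)$.

Indeed, the loop cannot stop while $S\subseteq W$, and the first team that meets $S$ has this property.

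**Step 2: many short chains exist.** A *chain* is a sequence $(A_L,\dots,A_0)$ with $A_i\in\mathcal P_i$. If $a_i$ is the root of $A_i$, the chain's *length* is
$$\sum_{i\le L}\operatorname{dep}(A_i)+\sum_{i<L}d(a_{i+1},a_i).$$
We claim that there is a multiset of at least $n/2$ *reference chains*, each of length at most $11\alpha\,\mathrm{OPT}$, in which each $A\in\mathcal P_i$ occurs at most $2q_i^2M_i$ times.

Let $T$ be a spanning team of depth at most OPT, with tree distance $d_T$. For each $i$ separately, repeatedly cut from $T$ the subtree of a lowest node whose remaining subtree has at least $M_i$ nodes. This gives connected *clusters* with sizes in $[M_i,2M_i)$, and a leftover of fewer than $M_i$ nodes around the root.

The *core* of a cluster consists of the $M_i/q_i=q_i^{2C}$ nodes of the cluster nearest to its root in $d_T$, with ties broken in favor of ancestors. Each core is a team. The cores of scale $i$ contain at most $n/q_i$ robots in total.

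Call a robot $v$ *bad* if, for some $i$, either

- $v$ is in the leftover of scale $i$; or
- its cluster of scale $i$ contains a core robot of scale $i+1$ or a robot reserved above scale $i$.

The first case accounts for at most $2M_L\le n/4$ robots. The second accounts for at most
$$\sum_{i<L}2M_i\cdot\frac{3n}{q_{i+1}}=\sum_{i<L}\frac{6n}{q_i}\le \frac n4 .$$

Let $v$ be a robot that is not bad. Let $X_i$ be its cluster of scale $i$, with root $r_i$ and core depth $t_i$. Every edge of $T$ joining two parts of scale $i+1$ has a core robot as its lower endpoint. Since $X_i$ is connected and avoids those cores, it lies inside $X_{i+1}$ and outside the core of $X_{i+1}$. Thus $r_{i+1}$ is an ancestor of $r_i$, and $d_T(r_{i+1},r_i)\ge t_{i+1}$. Together with $t_0\le\mathrm{OPT}$, this gives $\sum_i t_i\le2\,\mathrm{OPT}$.

By (P), choose $A_i\in\mathcal P_i$ that meets the core of $X_i$ and has depth at most $\alpha t_i$. Then $d(a_i,r_i)\le(\alpha+1)t_i$, so the resulting chain has length at most
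$$(3\alpha+2)\sum_i t_i+\mathrm{OPT}\le11\alpha\,\mathrm{OPT}.$$
A team in $\mathcal P_i$ meets at most $q_i^2$ clusters of scale $i$, so it is chosen for at most $2q_i^2M_i$ robots $v$. This proves the claim.

**Step 3: find short chains greedily.** Give each team in $\mathcal P_i$ capacity $u_i=q_i^3M_i$. Repeat the following $\lceil n/2\rceil$ times: choose a shortest chain whose teams all have spare capacity, and use one unit of capacity of each. Each choice is a shortest-path computation.

After $g<n/2$ choices, at most $g/u_i$ teams of scale $i$ are full. The full teams block at most $\sum_i 2g/q_i<n/2$ reference chains. So the next chain exists and has length at most $11\alpha\,\mathrm{OPT}$.

**Step 4: wake the robots.** In the union of the chosen chains, take a shortest-path forest rooted at the teams of scale $L$. Every path from a root of this forest has length at most $11\alpha\,\mathrm{OPT}$.

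Put $K=(2C+2)(2C+4)$. A team of scale $i+1$ has at most $u_{i+1}=q_i^K$ children. The number of roots is at most $n<8M_{L+1}\le q_L^K$.

Apply Lemma 4 at $o$ to the reserved parts of the root teams. Whenever a robot is left at the root of some $\hat A$, let it apply Lemma 4 to the reserved parts of the children of $A$. This process ends by time $2(K+1)(1+11\alpha)\mathrm{OPT}$. It wakes at least $n/(2u_0)$ reserved teams of scale 0. Since $u_0$ is a constant, $O(1)$ doubling rounds wake the remaining robots. ∎

## 3. A normal form for recruiting

The first lemma is a variant of the signature counting of Pach, Solymosi and Tardos [10].

**Lemma 5.** Suppose a rooted tree has $m$ leaves, all $k$ edges below the root. Then it has a subtree containing the root in which, for $0\le j<k$, every node $j$ edges below the root has exactly $2^{\sigma_j}$ children. Here the $\sigma_j$ are nonnegative integers with
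$$|\sigma|:=\sum_j\sigma_j\ge(\log m-k)/2.$$

*Proof.* Say that a leaf *realizes* the empty sequence, and that a node realizes $(i,\sigma')$ if at least $2^i$ of its children realize $\sigma'$. Let $f(x)$ be the sum of $2^{|\sigma|}$ over the sequences realized by $x$.

If exactly $p\ge1$ children of $x$ realize $\sigma'$, then $x$ realizes $(i,\sigma')$ for $0\le i\le\lfloor\log p\rfloor$. These sequences contribute at least $p\,2^{|\sigma'|}$ to $f(x)$. So $f(x)$ is at least the sum of $f$ over the children, and $f(\text{root})\ge m$.

If $S$ is the largest $|\sigma|$ realized by the root, then $m\le2^S\binom{S+k}{k}\le2^{2S+k}$. ∎

For an integer $h\ge1$ and a real $t>0$, put
$$H=32h,\qquad \delta=t/H,\qquad \Gamma=2^{32}.$$
A *profile* is a sequence $\ell_1,\dots,\ell_{h-1}$ of positive integer multiples of $\delta$ with sum at most $3t$. A *template* for this profile is a complete $\Gamma$-ary tree on distinct robots, with levels $1,\dots,h$, whose edges from level $j$ to level $j+1$ have length at most $\ell_j$. For an interval of levels $I=[i,j]$, write $\ell(I)=\ell_i+\dots+\ell_{j-1}$.

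**Lemma 6.** If $W$ contains a team $T$ of at least $8^H$ robots and depth at most $t$, then $W$ contains a template for some profile.

*Proof.* Give a node $x$ the *slot* $\min\{\lfloor d_T(\text{root},x)/\delta\rfloor,H-1\}$. Add dummy leaves of slot $H$ so that every robot has exactly two children. There are $|T|+1$ dummies.

For $0\le j\le H$, let $E_j$ be the set of topmost nodes of slot at least $j$. Form an auxiliary tree on the pairs $(x,j)$ with $x\in E_j$. The children of $(x,j)$ are the pairs $(y,j+1)$ with $y$ in the subtree of $x$. Let $K(x,j)$ be the set of robots of slot $j$ in that subtree. These sets are disjoint, and for $j<H$ the node $(x,j)$ has exactly $|K(x,j)|+1$ children.

The leaves of the auxiliary tree are the dummies, so Lemma 5 gives a subtree with $|\sigma|\ge H$. Replace each internal node $(x,j)$ of this subtree by a complete binary tree on $2^{\sigma_j}-1$ robots of $K(x,j)$, and hang its $2^{\sigma_j}$ child subtrees below that tree. If $\sigma_j=0$, simply skip the node. The result is a complete binary tree with at least $H$ levels, in which all robots on level $i$ have the same slot $s_i$.

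If $y\in K(x,s_i)$ is on level $i$ and $z$ is its child, then both lie in the subtree of $x$ in $T$. Hence
$$d(y,z)\le d_T(x,y)+d_T(x,z)\le(s_{i+1}-s_i+2)\delta.$$
Over the first $H$ levels these bounds sum to at most $3t$. Keeping levels $1,33,\dots,1+32(h-1)$ gives the template. ∎

A *layered tree* is a complete 4-ary tree labelled by robots so that labels on the same level are distinct. A robot may appear on several levels.

**Lemma 7.** A layered tree with $p$ levels and depth $D$ yields a team of at least $2^p-1$ robots and depth at most $7D$.

*Proof.* Go from the top down, starting with the root. Keep a node if its parent was kept and its robot was not kept earlier. The numbers $a_j$ of kept nodes satisfy $a_1=1$ and, by induction,
$$a_{j+1}\ge4a_j-(a_1+\dots+a_j)\ge2a_j.$$
Now sort the children of each kept node by distance from it. Link each node to its first child and to its next sibling. This gives a team in which each old edge is replaced by a path at most 7 times as long. ∎

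The *template problem* with factor $\beta\ge1$ is the following. The input is $W$, $h$, $t$ and a profile, with $8^H\le n$. If $W$ contains a template, we must find a layered tree in $W$ with at least $h/24$ levels and depth at most $\beta t$.

**Proposition 8.** Polynomially many calls to an algorithm for the template problem give a $14\beta$-recruiter.

*Proof.* Given $q$, let $h=24\lceil\log(q+1)\rceil$. Then $8^H\le q^C\le n$. Let $\tau=\tau_{q^C}(W)$. If $\tau=0$, return $q$ robots that share a point.

Otherwise the longest edge of an optimal team has length in $[\tau/n,\tau]$. So some number $t=2^jd(u,v)$ with $0\le j\le\lceil\log n\rceil$ lies in $[\tau,2\tau]$. Try all positive numbers of this form and all profiles. There are at most $2^{3H}\le n$ profiles for each $t$.

By Lemma 6, some trial returns a layered tree with at least $h/24$ levels and depth at most $2\beta\tau$. Take the shallowest output with that many levels, apply Lemma 7, and prune to $q$ robots. ∎

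It remains to solve the template problem. In the next two sections, $T^*$ is a fixed template that is unknown to the algorithm.

## 4. Arbitrary metrics

We solve the template problem with $\beta=33k$ in time $n^{O((\log n)^{1/k})}$. By Propositions 3 and 8, this proves Theorem 2. The search is in the style of recursive greedy [7]. Related tree-finding problems are studied in [5].

**The hierarchy.** Let $b=\max\{4,\lfloor(3H)^{1/k}\rfloor+1\}$. Since $3H\le\log n$, we have $b=O((\log n)^{1/k})$.

Place level $j$ at coordinate $\ell_1+\dots+\ell_{j-1}$. Starting from $[1,h]$, split each interval $I$ of at least two levels by cutting its span into $b$ equal parts. This gives nonempty intervals $J_1,\dots,J_c$ with $2\le c\le b$ and $\ell(J_s)\le\ell(I)/b$. After $k$ splits the length is below $\delta$, so the hierarchy has height at most $k$.

A *resource* is a pair (robot, level). An *$I$-gadget* is a layered tree whose levels are numbered by $I$. We regard gadgets and $T^*$ as sets of resources. For a node $x$ of $T^*$ and a set $F$ of resources, define
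$$w(x,F)=\sum_{y\in F\cap T^*_x}8^{-(\operatorname{level}(y)-\operatorname{level}(x))},$$
where $T^*_x$ is the subtree rooted at $x$. A gadget *meets* $x$ if it shares a resource with $T^*_x$.

**Lemma 9.** For every interval $I$ of height $k_I$ in the hierarchy, we can compute in time $n^{O(b)}$ a family $\mathcal G(I)$ of resource-disjoint $I$-gadgets such that:

- (a) each gadget has diameter at most $4\ell(I)$ in the metric and depth at most $11k_I\ell(I)$;
- (b) $w(x,\bigcup\mathcal G(I))\ge1$ for every node $x$ of $T^*$ on the first level of $I$.

For $I=[1,h]$, property (b) shows that the family is nonempty, and (a) gives $\beta=33k$.

*Proof.* For a single level, take all one-node gadgets. Otherwise suppose the families for the parts $J_1,\dots,J_c$ of $I$ are known. Let $e_s$ be the profile entry between $J_s$ and $J_{s+1}$.

A $J_s$-gadget has $4^{|J_s|}$ *openings* for children, four below each leaf. Call $A\in\mathcal G(J_s)$ and $A'\in\mathcal G(J_{s+1})$ *compatible* if all distances between their robots are at most
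$$e_s+6\ell(J_s)+5\ell(J_{s+1}).$$
Call a gadget *near* a robot $v$ if all its robots are within $2\ell(I)$ of $v$.

In the following procedure $A\in\mathcal G(J_s)$, and $F$ is a set of forbidden resources disjoint from $A$.

> **Grow**$(v,s,A,F)$. If $s=c$, return $A$. Otherwise set $Z=A$ and scan the gadgets $A'\in\mathcal G(J_{s+1})$ once. If $A'$ is near $v$, compatible with $A$, and disjoint from $F\cup Z$, call Grow$(v,s+1,A',F\cup Z)$. If that call succeeds, add its result to $Z$ at an unused opening of $A$. Return $Z$ as soon as all openings of $A$ are used. If the scan ends first, fail.

The main loop starts with $F=\emptyset$. For every $v\in W$ and every $A\in\mathcal G(J_1)$ that is near $v$ and disjoint from the current $F$, it calls Grow$(v,1,A,F)$. Each successful result is added to $\mathcal G(I)$ and to $F$.

Each family has at most $n$ members and the recursion has depth at most $b$. There are $O(h)$ intervals, so the total time is $n^{O(b)}$. Nearness gives the diameter bound. Along any path, the new edges have total length at most $11\ell(I)$, which gives the depth bound. This proves (a).

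For (b), note that $F$ and $Z$ are always unions of whole gadgets from the families $\mathcal G(J_s)$. So each such gadget is either contained in $F\cup Z$ or disjoint from it.

*Claim.* Let $v$ be a node of $T^*$ on the first level of $I$, and let $x\in T^*_v$ be on the first level of $J_s$. If $A$ meets $x$ and $w(x,F)<1$, then Grow$(v,s,A,F)$ succeeds.

We use downward induction on $s$, the case $s=c$ being trivial. Suppose the call fails, and consider the final $Z$. It has at most $4^i$ nodes that are $i$ levels below its root. Hence $w(x,Z)<2$ and $w(x,F\cup Z)<3$.

Put $r=|J_s|$. The node $x$ has $\Gamma^r$ descendants $y$ on the first level of $J_{s+1}$, and their values $w(y,F\cup Z)$ sum to less than $3\cdot8^r<\Gamma^r$. So some such $y$ has $w(y,F\cup Z)<1$. By (b) for $J_{s+1}$, some $A'\in\mathcal G(J_{s+1})$ meets $y$ and is not contained in $F\cup Z$. It is therefore disjoint from $F\cup Z$.

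The gadget $A'$ has a robot within $\ell(I)$ of $v$, and its diameter is at most $4\ell(J_{s+1})\le\ell(I)$. So it is near $v$. It is also compatible with $A$, because all of $A$ is within $5\ell(J_s)$ of $x$, all of $A'$ is within $5\ell(J_{s+1})$ of $y$, and $d(x,y)\le\ell(J_s)+e_s$.

The scan therefore called Grow on $A'$ with a subset of the final $F\cup Z$. That call succeeded by induction, so $A'\subseteq Z$. This contradiction proves the claim.

Finally, suppose (b) fails for $x$, so that $w(x,F)<1$ at the end of the main loop. By (b) for $J_1$, some $A\in\mathcal G(J_1)$ meets $x$ and is disjoint from $F$. As above, $A$ is near $x$. By the claim, the main loop's call with $v=x$ and this $A$ succeeded. Hence $A\subseteq F$, a contradiction. ∎

## 5. Planar graphs, minor-free graphs and polygons

We now solve the template problem with $\beta=38$ in polynomial time, which proves Theorem 1. We use the following separator theorem.

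**Path separators** (Thorup [12] for planar graphs, Abraham and Gavoille [1] in general). For every fixed excluded minor there is a constant $\kappa$ with the following property. From any connected weighted graph excluding the minor, one can delete vertices in at most $\kappa$ steps so that each remaining component has at most half the vertices. Each step deletes at most $\kappa$ paths that are shortest paths in the graph remaining before that step. The paths can be found in polynomial time.

Polygons reduce to planar graphs. Draw all segments between mutually visible points among the polygon's vertices, the robots and $o$, and subdivide them at their intersections. This gives a plane graph of polynomial size with the same distances between robots. Rounding its edge lengths to rationals within a factor 2 loses only a constant factor.

So let $G$ be a connected graph excluding the minor. Let $N$ be the maximum of $n$, $|V(G)|$ and a sufficiently large constant depending on $\kappa$. Put
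$$r=\lfloor\tfrac12\log\log N\rfloor,\qquad Q=4^r,$$
so that $\frac14\log N<Q\le\log N$.

The plan is to guess a short description of how paths of the template cross the separators. The paths that fit one description have a series-parallel structure, on which a dynamic program is exact.

### 5.1 Units

A complete 4-ary tree with at most $r$ levels has fewer than $Q$ nodes. A shallowest such tree on distinct robots of a given set can be found in time $2^{O(Q)}n^{O(1)}=N^{O(1)}$ by deterministic color-coding [2]. For each coloring in a perfect hash family, use a dynamic program indexed by root, height and set of colors.

If $h<2r$, this solves the template problem directly, with $\min\{h,r\}\ge h/2$ levels.

Otherwise let $b=\lfloor h/r\rfloor\ge2$. Divide the first $br$ levels into consecutive intervals $J_1,\dots,J_b$ of $r$ levels each. Again let $e_s$ be the profile entry between $J_s$ and $J_{s+1}$.

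For each $s$, greedily compute a maximal family $\mathcal U_s$ of robot-disjoint complete 4-ary trees in $W$, each on distinct robots, with $r$ levels and depth at most $\ell(J_s)$. Call these trees *units*. Distances to a unit are measured to its root.

Let $R$ be the tree obtained from $T^*$ by keeping only the first level of each $J_s$. It is a complete $Q^{16}$-ary tree with $b$ layers.

For a node $x$ in layer $s$ of $R$, maximality implies that some unit of $\mathcal U_s$ shares a robot with the part of $T^*_x$ in $J_s$. Assign one such unit to $x$. It is within $2\ell(J_s)$ of $x$. Each unit is assigned to at most $Q$ nodes of its layer.

Units assigned to adjacent nodes in layers $s$ and $s+1$ are at distance at most
$$\lambda_s=3\ell(J_s)+e_s+2\ell(J_{s+1}),\qquad\text{and}\qquad\sum_s\lambda_s\le15t.$$

### 5.2 Portals and types

Applying the separator theorem recursively gives graphs
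$$G=G_1\supseteq G_2\supseteq\dots\supseteq G_{D+1}=\emptyset,\qquad D\le\kappa(\log N+1).$$
In round $i$, at most $\kappa$ shortest paths of $G_i$ are deleted from each component of $G_i$. On each deleted path choose a maximal set of *portals* that are pairwise more than $\delta$ apart along the path.

The *list* of a vertex $v$ contains, for every $i$ with $v\in G_i$, the portals of round $i$ within distance $17t$ of $v$ in $G_i$. Fix an order on each list. A unit has the list of its root. These lists are a metric analogue of weak reachability sets [8].

Each deleted path is shortest in its graph $G_i$, so it contributes at most $34H+1$ portals to a list. Every list therefore has size $O(\kappa^2\log^2N)$, which is at most $Q^3$ by the choice of $N$.

A *trace* is a sequence $x_1,\dots,x_{2b-1}$ in which $x_{2s-1}\in\mathcal U_s$ and each $x_{2s}$ is a vertex. A *type* consists of:

- a full binary tree whose nodes, read in in-order, are the positions $1,\dots,2b-1$, so that its leaves are the odd positions;
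- an index $\iota_p\in\{1,\dots,Q^3\}$ for each non-root position $p$.

A trace *obeys* the type at $p$ if its value at the parent of $p$ is entry number $\iota_p$ in the list of $x_p$. It *fits* the type if it obeys it at every non-root position and
$$d(x_{2s-1},x_{2s})\le\lambda_s+\delta,\qquad d(x_{2s},x_{2s+1})\le\lambda_s+\delta\qquad(1\le s<b).\tag{1}$$
There are at most $4^{b-1}Q^{6(b-1)}\le Q^{7(b-1)}$ types.

For each edge of $R$, fix a shortest path in $G$ between the two assigned units. Let the *round* of the edge be the first round $i$ that deletes a vertex of this path. Then the whole path lies in $G_i$. Assign to the edge a portal of round $i$ that is within $\delta$ of that vertex along a deleted path. Every root-to-leaf path of $R$ now has a trace, made of its units and portals, and this trace satisfies (1).

**Lemma 10.** Each of these traces fits some type.

*Proof.* Take as root an even position whose edge has the least round, and recurse on the positions to its left and to its right.

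Let $p$ be a position whose parent $p'$ has round $i$. Every edge represented at an even position from $p$ to $p'$, inclusive, has round at least $i$. So the shortest paths of these edges, and their detours to the assigned portals, all lie in $G_i$. They contain a walk from $x_p$ to $x_{p'}$ of length at most $15t+2\delta\le17t$. Hence $x_{p'}$ is in the list of $x_p$, and we let $\iota_p$ be its index. ∎

### 5.3 Routings

Fix a type and a set $S$ of odd positions. A *routing* is a process of the following kind. Start with one token. At each position in turn, every token chooses a value. At a position in $S$, all tokens must choose different units, and each then splits into $Q$ tokens that inherit its history. At the end, every history must be a trace that fits the type.

**Lemma 11.** For some type and some $S$ with $|S|\ge(b-1)/8$, a routing exists.

*Proof.* By Lemma 10, some type is fitted by at least $Q^{9(b-1)}$ root-to-leaf paths of $R$. Apply Lemma 5 to their union. We obtain a subtree $R'$ with
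$$|\sigma|\ge\tfrac12(b-1)(9\log Q-1)\ge4(b-1)\log Q .$$
Every $\sigma_j$ is at most $16\log Q$, so at least $(b-1)/8$ of them are at least $2\log Q$. Let $S$ consist of the positions of the layers entered by these steps.

Move tokens down $R'$, keeping at most $Q$ on each node. To enter a layer outside $S$, move all tokens on a node to one of its children.

Before entering a layer in $S$, any $m$ tokens occupy at least $m/Q$ nodes. These nodes have at least $mQ$ children, to which at least $m$ different units are assigned. By Hall's theorem, the tokens can move to children with pairwise different units. After the split there are again at most $Q$ tokens on each node.

All histories are traces of root-to-leaf paths of $R'$, so they fit the type. ∎

**Lemma 12.** Given a type and $S$, we can find a routing in polynomial time if one exists.

*Proof.* Through the indices $\iota$, a value at a position determines the values at all ancestors of that position. The positions adjacent to a leaf are among its ancestors. Call a unit *usable* at its position if all these ancestor values exist and satisfy the inequalities in (1) that involve the unit. A trace fits the type exactly when it obeys the type everywhere and all its units are usable.

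Let $I_p$ be the interval of positions in the subtree of $p$. Say that $m$ tokens can *cross $I_p$ through $x$* if the routing process can be run on $I_p$, starting with $m$ tokens, so that every history has value $x$ at $p$, uses only usable units, and obeys the type on $I_p\setminus\{p\}$.

We define numbers $c_p(x)\in\{0,1,2,\dots,\infty\}$ such that this is possible exactly when $m\le c_p(x)$.

At a leaf $p$, put $c_p(x)=0$ if $x$ is not usable. If $x$ is usable, put $c_p(x)=1$ when $p\in S$ and $c_p(x)=\infty$ otherwise.

If $p$ has left child $p'$ and right child $p''$, put
$$c_p(x)=\min\Bigg\{\sum_{x'\mapsto x}c_{p'}(x'),\ \ \Bigg\lfloor Q^{-|S\cap I_{p'}|}\sum_{x''\mapsto x}c_{p''}(x'')\Bigg\rfloor\Bigg\},$$
where the sums run over the values at $p'$ and at $p''$ that determine $x$ at $p$.

For necessity, note that the first unit chosen by a token in $I_{p'}$ determines the value $x'$ for that token and all its descendants. So the $m$ tokens fall into groups indexed by $x'$, of sizes at most $c_{p'}(x')$. The same argument applies to the $mQ^{|S\cap I_{p'}|}$ tokens that then enter $I_{p''}$.

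For sufficiency, divide the tokens into such groups, first for $I_{p'}$ and then for $I_{p''}$, and route each group by induction. Different groups never choose the same unit at a position, because the unit determines the group.

A routing exists exactly when $c_{\rm root}(x)\ge1$ for some $x$, and the recursion constructs it. There are never more than $Q^b\le4^h\le n$ tokens. ∎

**Proof of Theorem 1.** Try all types and all $S$ with $|S|\ge(b-1)/8$. There are at most $Q^{7b}2^b\le4^{8h}\le n$ choices. By Lemmas 11 and 12, we find a routing.

The units chosen at the positions of $S$ form a complete $Q$-ary tree, with robot-disjoint units in each layer. Each unit has $Q$ openings, four below each leaf. Attach its $Q$ child units at these openings.

The result is a layered tree. Since $h<(b+1)r\le3(b-1)r$, it has $r|S|\ge h/24$ levels. By (1) and the triangle inequality, its depth is at most
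$$2\sum_s\ell(J_s)+2\sum_{s<b}(\lambda_s+\delta)\le6t+30t+2t=38t.$$
This solves the template problem, and Propositions 3 and 8 complete the proof. ∎

## 6. Bounded-degree spanning trees

Könemann, Levin and Sinha [9] give an $O(\sqrt{\log_B n})$-approximation for the minimum-diameter spanning tree of maximum degree $B$ in a metric.

**Corollary 13.** For every $B\ge3$, this problem has the approximation ratios and running times of Theorem 2.

*Proof.* We may assume $B\le n$. Put $B-2$ sleeping robots at every point, and put $o$ at any point. Root an optimal tree, of diameter $D^*$, at a leaf. Every node then has at most $B-1$ children, so $\mathrm{OPT}\le2D^*$.

Conversely, take any schedule, with simultaneous events in causal order. Say that a robot *discovers* a point if it performs the first wake-up there. The first discovered point is the root. The parent of any other point is the point previously discovered by the same robot, or that robot's home if there is none.

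Each point has at most $B-1$ children: one through its discoverer, and one through each of its own robots. By the triangle inequality, the depth of this tree is at most the makespan, so its diameter is at most twice the makespan. ∎

## References

1. I. Abraham and C. Gavoille. Object location using path separators. PODC 2006.
2. N. Alon, R. Yuster and U. Zwick. Color-coding. *J. ACM* 42 (1995).
3. E. M. Arkin, M. A. Bender, S. P. Fekete, J. S. B. Mitchell and M. Skutella. The Freeze-Tag Problem: how to wake up a swarm of robots. SODA 2002; *Algorithmica* 46 (2006). arXiv:cs/0402045.
4. E. M. Arkin, M. A. Bender, D. Ge, S. He and J. S. B. Mitchell. Improved approximation algorithms for the freeze-tag problem. SPAA 2003.
5. É. Bamas and L. Rohwedder. Better trees for Santa Claus. STOC 2023.
6. N. Bonichon, A. Casteigts, C. Gavoille and N. Hanusse. Freeze-Tag in $L_1$ has wake-up time five. arXiv:2402.03258 (2024).
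7. M. Charikar, C. Chekuri, T. Cheung, Z. Dai, A. Goel, S. Guha and M. Li. Approximation algorithms for directed Steiner problems. *J. Algorithms* 33 (1999).
8. H. A. Kierstead and D. Yang. Orderings on graphs and game coloring number. *Order* 20 (2003).
9. J. Könemann, A. Levin and A. Sinha. Approximating the degree-bounded minimum diameter spanning tree problem. *Algorithmica* 41 (2005).
10. J. Pach, J. Solymosi and G. Tardos. Remarks on a Ramsey theory for trees. *Combinatorica* 32 (2012).
11. F. Rajabi-Alni, A. Bagheri and B. Minaei-Bidgoli. Approximation algorithms for the Freeze Tag Problem inside polygons. arXiv:2411.02882 (2024).
12. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51 (2004).
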